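\documentclass[12pt,a4paper]{article}
\usepackage{amssymb}
\usepackage{amsmath}
\usepackage{amsthm}

\newcommand{\Ad}{\mathrm{Ad}}
\newcommand{\End}{\mathrm{End}}
\newcommand{\tr}{\mathrm{tr}}
\newcommand{\dd}{\,\mathrm{d}}

\newtheorem{lem}{Lemma}
\newtheorem{thm}{Theorem}
\newtheorem{thmletter}{Theorem}
\renewcommand{\thethmletter}{\Alph{thmletter}}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem*{remark}{Remark}

\begin{document}

\begin{center}
{\large\textbf{Equidistribution of random walks on compact Lie groups at exponentially small scales}}

\vspace{5mm}

{\footnotesize \textbf{Keywords:} mixing time, total variation, analytic family, Hausdorff dimension, polynomial method, subharmonic function}

{\footnotesize \textbf{Mathematics Subject Classification (2020):} 60B15, 60G50, 22E30}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

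\begin{abstract}
Let $g_1(x),\dots,g_d(x)$ be elements of a compact, connected, simple Lie group which depend analytically and nontrivially on a real parameter $x$. We prove that outside a set of parameters of Hausdorff dimension zero, a random walk on these elements equidistributes at scale $e^{-ck}$ after $k$ steps as soon as they generate a dense subgroup. This is optimal up to the value of $c>0$. In particular, almost every pair of elements mixes at scale $\varepsilon$ in $O(\log(1/\varepsilon))$ steps. No algebraicity, Diophantine or transversality condition is assumed. The proof rests on a separation theorem for exponentially large families of polynomials of growing degree, and on a maximum principle for the random walk at complex parameters.
\end{abstract}

\section{Introduction}

Let $G$ be a compact, connected Lie group of dimension $n$ with simple Lie algebra, and let $\mu$ be its Haar probability measure. Consider the random walk $S_k=X_1X_2\cdots X_k$ whose steps are independent with common distribution $\nu$. The measure $\nu$ is called adapted if its support generates a dense subgroup. As $G$ has no nontrivial abelian quotient, the theorem of Kawada and It\^o \cite{KI} shows that $\nu^{*k}\to\mu$ weakly for every adapted $\nu$. Borda \cite{B1} proved that the path of an adapted walk equidistributes almost surely in each given Borel set exactly when some $\nu^{*k}$ is not singular, which on our groups is also the condition for convergence in total variation.

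A finitely supported walk never satisfies this condition. For such walks the basic question is the resolution down to which $S_k$ looks uniformly distributed. Let $\mu_\varepsilon$ be the uniform distribution on the ball of radius $\varepsilon$ about the identity, and put
\[ \Delta_k(\varepsilon)=\|\nu^{*k}*\mu_\varepsilon-\mu\|_{\mathrm{TV}} . \]
If $\nu$ has $d$ atoms, then $S_k$ takes at most $d^k$ values, so $\Delta_k(e^{-ck})\to2$ for $c>(\log d)/n$. The best one can hope for is therefore
\begin{equation}\label{goal}
\lim_{k\to\infty}\Delta_k(e^{-ck})=0\qquad\text{for some }c>0 .
\end{equation}
The known general bound is weaker. It follows by the Parseval formula from an estimate of Varj\'u \cite[Theorem 6]{V}; see \cite{B2} for a version in the Wasserstein metric.

\begin{thmletter}\label{thmA}
For every adapted $\nu$ we have $\Delta_k(\exp(-ck^{\gamma}))\to0$ with some $c>0$. Here $\gamma\in[1/3,1/2]$ depends only on $G$.
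\end{thmletter}

\noindent The exponential scale was reached under an arithmetic assumption by Bourgain and Gamburd \cite{BG1,BG2} for special unitary groups, and by Benoist and de Saxc\'e \cite{BS} in general.

\begin{thmletter}\label{thmB}
Let $\nu$ be adapted, and suppose that in a fixed basis $\Ad\,g$ has algebraic entries for all $g$ in its support. Then $\nu$ has a spectral gap. In particular, \eqref{goal} holds.
\end{thmletter}

\noindent Up to conjugation, Theorem \ref{thmB} covers only countably many finite generating sets. Algebraicity is used to keep distinct products of length $k$ at distance at least $e^{-Ck}$. Gamburd, Jakobson and Sarnak \cite{GJS} raised the problem of proving this Diophantine property, and the spectral gap, for almost all generators in $\mathrm{SU}(2)$. Kaloshin and Rodnianski \cite{KR} obtained the separation $e^{-Ck^2}$ for almost every pair. For the present state of the spectral gap problem see \cite{PS}.

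In this paper we prove \eqref{goal} for all but a very small set of members of an arbitrary analytic family. Let $I\subseteq\mathbb R$ be an open interval, and let $g_1,\dots,g_d:I\to G$ be real analytic. We call this family nontrivial if $\tr\,\Ad\,w(x)$ is not constant for some word $w$ in the $g_s^{\pm1}$. This excludes families obtained by conjugating a single tuple.

\begin{thm}\label{main}
For every nontrivial analytic family there is a set $E\subset I$ of Hausdorff dimension zero with the following property. Let $x\in I\setminus E$, let $p_1,\dots,p_d>0$ have sum $1$, and let $\nu=\sum_sp_s\delta_{g_s(x)}$. The following are equivalent.
\begin{enumerate}
\item[(i)] $\nu$ is adapted.
\item[(ii)] $\Delta_k(e^{-ck})\to0$ for some $c>0$.
\end{enumerate}
\end{thm}

\noindent The walk need not be symmetric, and the generators may satisfy relations. For example, the theorem applies to the two rotations by the same angle $x$ about two perpendicular axes in $\mathbb R^3$, and gives \eqref{goal} for all angles outside a set of dimension zero. Slicing $G^d$ into curves leads to the following.

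\begin{cor}\label{generic}
Let $d\ge2$. The tuples in $G^d$ which generate a dense subgroup, but violate \eqref{goal} for some choice of positive weights, form a set of Hausdorff dimension at most $dn-1$. In particular, almost every $d$-tuple satisfies \eqref{goal} for all positive weights.
\end{cor}

We do not prove a spectral gap. By \cite[Theorem 1.1]{BS}, that would amount to exponentially fast convergence in \eqref{goal}. What we obtain is the order $\log(1/\varepsilon)$ of the mixing time at scale $\varepsilon$ which a spectral gap would give.

Theorem \ref{main} is an analogue of the theorem of Hochman \cite{H} on analytic families of self-similar measures. In that setting contraction bounds the order of contact between two words, viewed as functions of the parameter. In a compact group there is no such bound, as iterated commutators show. We deal with high order contact in two steps. First, we show that at a typical parameter, two typical words which are very close must stay close on a disc of radius $\exp(-k^{3/8})$. For this we lift curves to a space of jets and interpolate by a polynomial. This idea comes from the work of Ellenberg, Solymosi and Zahl on tangencies \cite{ESZ,Z1,Z2}, and from the decoding of multiplicity codes \cite{K}; here the order of the jets has to grow as a power of $k$. Second, we use the positive Lyapunov exponents at nonreal parameters to show that only exponentially few words can be close on such a disc. This step is in the spirit of the bound of Borwein, Erd\'elyi and K\'os \cite{BEK} on multiple zeros of polynomials with bounded coefficients. The method of Bourgain and Gamburd then completes the proof.

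\section{Results}

\subsection{Preliminaries}

We fix a bi-invariant Riemannian metric on $G$, and write $\mathfrak g$ for its Lie algebra. The closed disc in $\mathbb C$ with center $z$ and radius $r$ is $D(z,r)$. Constants denoted by $C$, and those implied by $O$ and $\ll$, may depend on the fixed data of a statement, but never on the length of the walk. This length is always assumed to be large enough.

The group $K=\Ad\,G$, with Lie algebra $\mathfrak k$, acts unitarily and irreducibly on $\mathfrak g_{\mathbb C}$. Let $K_{\mathbb C}\subset\mathrm{GL}(\mathfrak g_{\mathbb C})$ be its complexification. Given an analytic family, we also write $g_s(z)\in K_{\mathbb C}$ for the holomorphic extension of $\Ad\,g_s$ to a neighborhood of $I$. For $\omega\in\{1,\dots,d\}^k$ let $g_\omega=g_{\omega_1}\cdots g_{\omega_k}$ and $\Pr(\omega)=p_{\omega_1}\cdots p_{\omega_k}$. We call $x\in I$ regular if the $g_s(x)$ generate a dense subgroup, and there is no $b\in\mathfrak k$ with $g_s'(x)=[b,g_s(x)]$ for all $s$.

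For an irreducible unitary representation $\pi$ of $G$, let $d_\pi$ be its dimension, $|\pi|$ the norm of its highest weight, and $\hat\vartheta(\pi)=\int\pi\dd\vartheta$. The Weyl dimension formula gives $d_\pi\gg|\pi|$ and $\sum_{|\pi|\le R}d_\pi^2\ll R^n$ for $R\ge1$. We write $Y^{(\rho)}$ for the $\rho$-neighborhood of $Y\subseteq G$, and identify absolutely continuous measures with their densities. We shall use the flattening lemma of Benoist and de Saxc\'e \cite[Lemma 2.5]{BS}.

\begin{thmletter}\label{flat}
For all $\alpha,\kappa>0$ there is $\epsilon>0$ such that the following holds for small enough $\delta>0$. Let $\vartheta$ be a symmetric probability measure on $G$ with $\|\vartheta*\mu_\delta\|_2^2\ge\delta^{-\alpha}$. Suppose that $\vartheta*\vartheta(L^{(\rho)})\le\delta^{-\epsilon}\rho^\kappa$ for all $\rho\ge\delta$ and all proper, closed, connected subgroups $L$. Then $\|\vartheta*\mu_\delta*\vartheta*\mu_\delta\|_2\le\delta^\epsilon\|\vartheta*\mu_\delta\|_2$.
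\end{thmletter}

\subsection{The main theorems}

Theorem \ref{main} is a combination of three results. The first reduces \eqref{goal} to an estimate for balls. It asks for nothing near subgroups, and allows us to discard an event of small probability.

\begin{thm}\label{criterion}
Let $\nu$ be an adapted Borel probability measure on $G$. The following are equivalent.
\begin{enumerate}
\item[(i)] $\Delta_k(e^{-ck})\to0$ for some $c>0$.
\item[(ii)] There are $a,A>0$ and Borel sets $\mathcal G_k\subseteq G$ with $\nu^{*k}(\mathcal G_k)\to1$, such that $\nu^{*k}(\mathcal G_k\cap B)\le e^{-ak}$ for all large $k$ and all balls $B$ of radius $e^{-Ak}$.
\end{enumerate}
\end{thm}

The second is our substitute for transversality, and does not involve groups. By an $\alpha$-measure we mean a Borel measure $\beta$ on $[0,1)$ with $\beta(J)\le|J|^\alpha$ for all intervals $J$.

\begin{thm}\label{separation}
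For $0<\alpha<1$ and $C_0\ge1$ there are $A,k_0>0$ such that the following holds for $k\ge k_0$. Let $P_\omega$, $\omega\in\Omega$, be complex polynomials of degree at most $k^2$, with $|\Omega|\le e^{C_0k}$ and $|P_\omega|\le e^{C_0k}$ on $D(0,2)$. Then there are Borel sets $E_\omega\subseteq[0,1)$ with these properties.
\begin{enumerate}
\item[(i)] $\beta(E_\omega)\le\exp(-k^{1/3})$ for every $\omega$ and every $\alpha$-measure $\beta$.
\item[(ii)] If $x\in[0,1)\setminus(E_\omega\cup E_{\omega'})$ and $|P_\omega(x)-P_{\omega'}(x)|\le e^{-Ak}$, then $|P_\omega-P_{\omega'}|\le e^{-k}$ on $D(x,\exp(-k^{3/8}))$.
\end{enumerate}
\end{thm}

\begin{remark}
Each exceptional set belongs to one polynomial, and the union of all of them may be the whole interval. Estimating sublevel sets and summing over all pairs would lose a factor of the degree in the exponent $Ak$.
\end{remark}

The third result holds at every regular parameter.

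\begin{thm}\label{discs}
Let $x_0$ be a regular parameter of an analytic family, and fix positive weights $p_s$. There are $a>0$ and sets $\mathcal A_k\subseteq\{1,\dots,d\}^k$ with $\Pr(\mathcal A_k)\to1$, such that the following holds for large $k$. If $\mathcal C\subseteq\mathcal A_k$ and
\begin{equation}\label{close}
\|g_\omega-g_{\omega'}\|\le e^{-k/2}\quad\text{on }D(x_0,\exp(-k^{3/8}))
\end{equation}
for all $\omega,\omega'\in\mathcal C$, then $\Pr(\mathcal C)\le e^{-ak}$.
\end{thm}

\section{Separation of polynomials}

In this section we prove Theorem \ref{separation}. We start by showing that a polynomial varies slowly near most points.

\begin{lem}\label{slow}
Let $f\ne0$ be a polynomial of degree at most $q$ with values in a finite dimensional complex normed space. For all $T>0$ and all $\alpha$-measures $\beta$,
\[ \beta\Big(\Big\{x:\max_{D(x,T)}\|f\|>2\|f(x)\|\Big\}\Big)\ll qT^\alpha , \]
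with an implied constant depending only on $\alpha$.
\end{lem}

\begin{proof}
The function $\log\|f\|$ is subharmonic and at most $q\log^+|z|+O(1)$, so its Riesz measure $m$ has mass at most $q$. If $f(x)\neq0$ and $|z-x|\le T$, the Hadamard representation \cite[Chapter 4]{HK} gives
\[ \log\frac{\|f(z)\|}{\|f(x)\|}=\int\log\frac{|z-\zeta|}{|x-\zeta|}\dd m(\zeta)\le\int\log\Big(1+\frac{T}{|x-\zeta|}\Big)\dd m(\zeta). \]
For each $\zeta$, the $\beta$-integral of the last integrand is at most $(2T)^\alpha\int_0^\infty(e^t-1)^{-\alpha}\dd t$. The Markov inequality finishes the proof.
\end{proof}

The next lemma concerns a function whose Taylor series is concentrated near degree $j$. It selects about $j/100$ derivatives which together move in every direction.

\begin{lem}\label{jets}
Let $k$ be large, and let $j,W\ge1$ be integers with $10^4W^2\le j\le k$. Put $c_i=(j-i)!/j!$ and $\Lambda=k^{4W}$. There is a set of integers $\mathcal I\subseteq[0,j/2-1]$ with $|\mathcal I|\ge j/100$, depending only on $j$ and $W$, with the following property. If a polynomial $v(\zeta)=\sum_la_l\zeta^l$ satisfies
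\[ |a_j|\ge1,\qquad|a_l|\le3\min\{1,k^{W-|l-j|}\}\quad\text{for all }l, \]
then the curve $U=(c_iv^{(i)})_{i\in\mathcal I}$ satisfies $|U|,|U'|\le\Lambda$ on $D(0,1)$, and
\begin{equation}\label{span}
\max_{|\zeta|\le1}|\xi\cdot U'(\zeta)|\ge|\xi|/\Lambda\qquad\text{for all }\xi\in\mathbb C^{\mathcal I}.
\end{equation}
\end{lem}

\begin{proof}
Let $\mathcal I$ consist of the integers in the blocks $[48Wt,48Wt+W)$, where $0\le t<\lfloor j/(96W)\rfloor$. For $i\le j/2$ the coefficient of $\zeta^{l-i}$ in $c_iv^{(i)}$ is $a_l\binom li/\binom ji$, whose modulus is at most $2^{|l-j|}|a_l|$. Since $c_i=(j-i)c_{i+1}$, the upper bounds follow. The same estimate shows that the terms with $|l-j|>12W$ contribute at most $k^{-8W}\max_i|\xi_i|$ to $\xi\cdot U'$. We delete these terms from $v$. It is now enough to find a coefficient of $\xi\cdot U'$ of modulus at least $k^{-W}\max_i|\xi_i|$.

After the deletion, different blocks contribute to disjoint sets of degrees. The block starting at $i_0$ contributes $p(\partial/j)f_0$, where $\partial=\mathrm d/\mathrm d\zeta$ and
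\[ f_0=c_{i_0}v^{(i_0+1)},\qquad p(X)=\sum_{t=0}^{W-1}\xi_{i_0+t}\frac{c_{i_0+t}\,j^t}{c_{i_0}}X^t . \]
Write $[f]$ for the largest modulus of a coefficient of $f$. Then $[f_0]\ge1$, and $[p]\ge|\xi_i|$ for all $i$ in the block.

Suppose $f=\sum_{l=l_0}^{l_1}\phi_l\zeta^l$ with $j/4\le l_0\le l_1\le2j$ and $l_1-l_0\le25W$. We claim that
\begin{equation}\label{factor}
[(\partial/j-\lambda)f]\ge(1+|\lambda|)[f]/k\qquad\text{for all }\lambda\in\mathbb C .
\end{equation}
The coefficients on the left are $b_l=(l+1)\phi_{l+1}/j-\lambda\phi_l$. If $|\lambda|\ge l_0/j$, then $|\phi_l|\le|b_l|/|\lambda|+(l_1/l_0)|\phi_{l+1}|$. We iterate this downwards from $l_1$, noting that $(l_1/l_0)^{25W}\le e$ and $|\lambda|\ge(1+|\lambda|)/5$. If $|\lambda|<l_0/j$, then $|\phi_{l+1}|\le4|b_l|+|\phi_l|$, and we iterate upwards from $\phi_{l_0-1}=0$. In both cases $(1+|\lambda|)[f]\le400W\max_l|b_l|$, which proves \eqref{factor}.

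Now write $p=c\prod_t(X-\lambda_t)$, so that $[p]\le|c|\prod_t(1+|\lambda_t|)$. Applying \eqref{factor} to one factor after another, we get $[p(\partial/j)f_0]\ge k^{-W}[p]$, as required.
\end{proof}

\begin{proof}[Proof of Theorem \ref{separation}]
Let $\rho_i=(20/\alpha)^ik^{3/8}$, and let $i_*$ be the first index with $\rho_{i_*}\ge3C_0k/\alpha$. Then $i_*\le\log k$ and $\sum_{i\le i_*}\rho_i\ll k$. We shall split $\Omega$ into finer and finer classes. Contact of large order $j$ at scale $e^{-\rho_i}$ will force a class to shrink by a factor exponential in $j\rho_i$, and the size of $\Omega$ limits how often this can happen.

\medskip\noindent\textit{The exceptional sets.} A type is a list $(r_i,j_i,W_i,t_i,s_i,h_i)$, $1\le i\le i_*$, in which $r_i\in[e^{-2\rho_i},e^{-\rho_i}]$ is a power of $2$, and the other entries are integers with
\[ 0\le j_i,s_i<k,\qquad1\le W_i\le k^{0.26},\qquad|t_i|\le k^2,\qquad0\le h_i\le k^2 . \]
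There are $\exp(O(\log^2k))$ types. Fix one, and call $i$ active if $j_i\ge10^4W_i^2$. For active $i$ take $\mathcal I_i$, $\Lambda_i$ and the numbers $c_l$ from Lemma \ref{jets} with $(j,W)=(j_i,W_i)$, and define
\[ \gamma_{i,\omega}(z)=\big(e^{t_i}c_lr_i^lP_\omega^{(l)}(z)\big)_{l\in\mathcal I_i}\in\mathbb C^{m_i},\qquad m_i=|\mathcal I_i| . \]
Tile $\mathbb C^{m_i}=\mathbb R^{2m_i}$ by the grid of half-open cubes of side $2k\Lambda_i$ which has a vertex at $2s_i\Lambda_i(1,\dots,1)$.

For each dyadic interval $J\subseteq[0,1)$ of length $r_i$ we define a partition $\mathcal P_i(J)$ of $\Omega$. Let $r_0=1$, and let $\mathcal P_0([0,1))$ be trivial. Let $J^+$ be the dyadic interval of length $r_{i-1}$ containing $J$. If $i$ is not active, put $\mathcal P_i(J)=\mathcal P_{i-1}(J^+)$. Otherwise split each class of $\mathcal P_{i-1}(J^+)$ according to the cube containing $\gamma_{i,\omega}(\min J)$.

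Call an active index $i$ deficient if
\begin{equation}\label{deficient}
h_i+2\rho_i<\alpha\rho_ij_i/2000 .
\end{equation}
Let $i$ be deficient, and fix $J^+$ and a class $\mathcal C\in\mathcal P_{i-1}(J^+)$. For every dyadic $J\subset J^+$ of length $r_i$, and every class of $\mathcal P_i(J)$ inside $\mathcal C$ with at least $e^{-h_i}|\mathcal C|$ elements, mark the point $\gamma_{i,\omega}(\min J)$ for one member $\omega$ of that class. At most $e^{h_i+2\rho_i}$ points are marked. The polynomials on $\mathbb C^{m_i}$ of degree at most $D_i=\lfloor e^{\alpha\rho_i/10}\rfloor$ form a space of dimension at least $(D_i/m_i)^{m_i}\ge e^{\alpha\rho_ij_i/2000}$. We can therefore fix a nonzero polynomial $F$ in this space which vanishes at all marked points.

Give this space the norm $\|Q\|=\max_{|y|\le R_i}|Q(y)|$, where $R_i=k^2\Lambda_iD_i$. For $\omega\in\mathcal C$, the map $z\mapsto F(\gamma_{i,\omega}(z)+\cdot)$ is a nonzero polynomial of degree at most $k^2D_i$ with values in that space. We include in $E_\omega$ the set of Lemma \ref{slow} for this map, with $T=e^{-\rho_i/2}$. We do so for all types, all deficient $i$, and all of the at most $e^{2\rho_{i-1}}=e^{\alpha\rho_i/10}$ intervals $J^+$. For a given type and index, the total measure is $\ll k^2e^{-3\alpha\rho_i/10}$. Finally, we include in every $E_\omega$ the sets of Lemma \ref{slow} for all nonzero differences of two of our polynomials, with $T=e^{-\rho_{i_*}}$. Their total measure is $\ll k^2e^{-C_0k}$. This proves (i).

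\medskip\noindent\textit{The type of a pair.} Let $x\notin E_\omega\cup E_{\omega'}$ and $u=P_{\omega'}-P_\omega$, and suppose that $|u|>e^{-k}$ somewhere on $D(x,e^{-\rho_0})$. To prove (ii), we must show that $|u(x)|\ge e^{-O(k)}$.

Write $u(z)=\sum_lu_l(z-x)^l$. Let $M(r)=\max_l|u_l|r^l$, and let $j(r)$ be the largest index attaining the maximum. Then $\log M(r)$ is a convex function of $\log r$ with slope $j(r)$. Since $M(1)\le2e^{C_0k}$ and $M(e^{-\rho_0})\ge e^{-2k}$, we have $j(r)\ll k^{5/8}$ for $r\le e^{-\rho_0}$.

The interval $[e^{-2\rho_i},e^{-\rho_i}]$ contains at least $\rho_i/(4\log k)$ disjoint intervals $[r/k,kr]$ with $r$ a power of $2$. Across one of them, the nondecreasing function $\log(1+j(\cdot))\le\log k$ grows by at most $4\log^2k/\rho_i$. Let $r_i$ be the corresponding $r$, and put
\[ j_i=j(r_i),\qquad W_i=\max\{1,\,j(kr_i)-j(r_i/k)\},\qquad t_i=\lceil-\log M(r_i)\rceil . \]
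Then $W_i\le\max\{1,8(1+j_i)k^{-3/8}\log^2k\}$. Hence these numbers lie in the permitted ranges, and $i$ is active whenever $j_i\ge10^4$. For $l>j(kr_i)$, comparison of the terms at radius $kr_i$ gives $|u_l|r_i^l\le k^{j(kr_i)-l}M(r_i)$, and similarly for $l<j(r_i/k)$. Thus for active $i$, Lemma \ref{jets} applies to $v(\zeta)=e^{t_i}u(x+r_i\zeta)$, and its curve is
\[ U(\zeta)=\gamma_{i,\omega'}(x+r_i\zeta)-\gamma_{i,\omega}(x+r_i\zeta). \]

Let $J_i$ be the dyadic interval of length $r_i$ containing $x$. The points $\gamma_{i,\omega}(\min J_i)$ and $\gamma_{i,\omega'}(\min J_i)$ are at distance at most $\Lambda_i$. In each of the $2m_i<k$ real coordinates they are separated by the grid for at most one value of $s_i$. We can thus choose the $s_i$ so that for every $i$, the elements $\omega$ and $\omega'$ lie in one class $\mathcal C_i$ of $\mathcal P_i(J_i)$. The partitions do not depend on the $h_i$, so we may complete the type by putting $h_i=\lceil\log(|\mathcal C_{i-1}|/|\mathcal C_i|)\rceil$. Note that $\sum_ih_i\ll k$.

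\medskip\noindent\textit{No index is deficient.} Suppose that $i$ is deficient. Let $F$ be the polynomial attached to $J_{i-1}$ and $\mathcal C_{i-1}$, drop the index $i$, and put
\[ Q_\zeta(y)=F(\gamma_\omega(x+r\zeta)+y),\qquad\tilde Q_\zeta(y)=F(\gamma_{\omega'}(x+r\zeta)+y)=Q_\zeta(y+U(\zeta)). \]
A polynomial $Q$ of degree at most $D$ is bounded by $(1+1/D)^D\|Q\|$ on the ball of radius $R+R/D$. Therefore a translation of length at most $\Lambda$ increases its norm by a factor of at most $e$, and $\|\nabla Q\|\le\|Q\|/\Lambda$ by the Cauchy inequality. Let $\epsilon=4e^{-\rho/2}$. Since $x\notin E_\omega\cup E_{\omega'}$, the Cauchy inequality in $\zeta$ shows that for $|\zeta|\le1$,
\[ \|\partial_\zeta Q_\zeta\|\le\epsilon\|Q_0\|,\qquad\|Q_\zeta-Q_0\|\le\epsilon\|Q_0\|,\qquad\|\partial_\zeta\tilde Q_\zeta\|\le\epsilon\|\tilde Q_0\|\le e\epsilon\|Q_0\| . \]
The chain rule gives
\[ U'(\zeta)\cdot\nabla Q_\zeta(y)=(\partial_\zeta\tilde Q_\zeta)(y-U(\zeta))-\partial_\zeta Q_\zeta(y). \]
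Also $\|U'(\zeta)\cdot\nabla(Q_\zeta-Q_0)\|\le\epsilon\|Q_0\|$. Together these yield $\|U'(\zeta)\cdot\nabla Q_0\|\le10\epsilon\|Q_0\|$ for all $|\zeta|\le1$. By \eqref{span} we conclude that $\|\nabla Q_0\|\le10\epsilon\Lambda\|Q_0\|$.

On the other hand, $|\mathcal C_i|\ge e^{-h_i}|\mathcal C_{i-1}|$, so $F$ has a zero in the cube containing $\gamma_\omega(\min J_i)$. This cube has diameter at most $R$. Hence $Q_\zeta(y)=0$ for some $|\zeta|\le1$ and $|y|\le R$, and so $|Q_0(y)|\le\epsilon\|Q_0\|$. It follows that
\[ \|Q_0\|\le(\epsilon+20\epsilon\Lambda R)\|Q_0\| . \]
But $\Lambda=e^{o(\rho)}$ and $D\le e^{\rho/10}$, so the factor on the right is less than $1$. This contradicts $F\ne0$.

\medskip\noindent\textit{Conclusion.} For each $i$, either $j_i<10^4$ or \eqref{deficient} fails. Thus $\sum_ij_i\rho_i\ll\sum_i(h_i+\rho_i)\ll k$. Since $j(e^{-\rho})\le j_i$ for $\rho\ge2\rho_i$,
\[ -\log M(e^{-\rho_{i_*}})\le2k+\int_{\rho_0}^{\rho_{i_*}}j(e^{-\rho})\dd\rho\le2k+2\rho_1j(e^{-\rho_0})+2\sum_{i=1}^{i_*}j_i\rho_{i+1}\ll k . \]
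The last sets included in $E_\omega$ ensure that $|u(x)|\ge M(e^{-\rho_{i_*}})/2$, and (ii) follows.
\end{proof}

\section{Random walks at complex parameters}

In this section we prove Theorem \ref{discs}. Suppose first only that the $g_s(x_0)$ generate a dense subgroup. A vector fixed by an average of unitary operators is fixed by each of them. Hence in any finite dimensional representation $\tau$ of $K$ without invariant vectors, $1-\sum_sp_s\tau(g_s(x))$ and its adjoint are invertible for real $x$ near $x_0$. In particular, there is a unique $b(x)\in\mathfrak k$, analytic in $x$, for which
\[ c_s=g_s^{-1}g_s'+b-g_s^{-1}bg_s\qquad\text{satisfy}\qquad\sum_sp_sc_s=0 . \]
Let $Q(x)=\sum_sp_s|c_s(x)|^2$. By uniqueness, $x_0$ is regular if and only if $Q(x_0)>0$. If $Q$ vanishes identically near $x_0$, then every word satisfies $w'=[b,w]$ there, and the family is trivial. So in a nontrivial family the zeros of $Q$ are isolated, and
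\begin{equation}\label{countable}
\text{all but countably many parameters with dense subgroup are regular.}
\end{equation}

From now on $x_0$ is regular. For $z=x+\mathrm iy$ near $x_0$ put $h(z)=\exp(\mathrm iyb(x))$ and
\[ \tilde g_s=h(z)^{-1}g_s(z)h(z)=g_s(x)\big(1+\mathrm iyc_s(x)+O(y^2)\big). \]
Fix an Iwasawa decomposition $K_{\mathbb C}=K\exp(\mathfrak a)\mathcal N$. For $g\in K_{\mathbb C}$ and $\kappa\in K$, define $g\cdot\kappa\in K$ and $\sigma(g,\kappa)\in\mathfrak a$ by $g\kappa\in(g\cdot\kappa)e^{\sigma(g,\kappa)}\mathcal N$. Then $\sigma(gg',\kappa)=\sigma(g,g'\cdot\kappa)+\sigma(g',\kappa)$. Expansions of Lyapunov exponents like the following one appear in \cite{DK} and \cite{SS}; we need a version with a tail bound.

\begin{lem}\label{drift}
There are a constant $C$ and a vector $H$ in the open positive Weyl chamber of $\mathfrak a$ with the following property. For every $0<\theta<1$ there is $0<r_0<1$ such that for all $z\in D(x_0,r_0)$, $\kappa\in K$ and $\ell,t\ge1$,
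\[ \Pr\big(|\sigma(\tilde g_{\omega_1}\cdots\tilde g_{\omega_\ell},\kappa)-\ell y^2H|>\theta\ell y^2+t\big)\le Ce^{-\theta t/C}. \]
\end{lem}

\begin{proof}
By the polar decomposition, $\tilde g_s\in K\exp(\mathrm iY_s)$ with $Y_s=yc_s(x)+y^2d_s(x)+O(|y|^3)\in\mathfrak k$. Let $\pi$ be an irreducible representation of $K$ with highest weight $\lambda$ and unit highest weight vector $v_\lambda$, and let $v=\pi(\kappa)v_\lambda$. Then
\begin{align*}
\lambda(\sigma(\tilde g_s,\kappa))&=\log|e^{\mathrm i\pi(Y_s)}v|\\
&=\langle\mathrm i\pi(Y_s)v,v\rangle+|\pi(Y_s)v|^2-|\langle\pi(Y_s)v,v\rangle|^2+O(|y|^3).
\end{align*}
We use this for finitely many $\lambda$ spanning $\mathfrak a^*$. As the $c_s$ have mean zero, we get
\[ \sum_sp_s\sigma(\tilde g_s,\kappa)=y^2f_x(\kappa)+O(|y|^3), \]
where $f_x$ lies in a fixed finite dimensional, left invariant space of functions $K\to\mathfrak a$.

Now integrate over $\kappa$. The terms linear in $d_s$ vanish. Summing $|\pi(Y)v_\lambda|^2$ over an orthonormal basis of $\mathfrak k$ gives the Casimir eigenvalue $|\lambda|^2+2\langle\lambda,\varrho\rangle$, where $\varrho$ is the half-sum of the positive roots. Summing $|\langle\pi(Y)v_\lambda,v_\lambda\rangle|^2$ gives $|\lambda|^2$. Since $\mathfrak k$ is irreducible, the mean of $f_x$ is $Q(x)H_0$, where $\lambda(H_0)=2\langle\lambda,\varrho\rangle/n$. We put $H=Q(x_0)H_0$.

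By the invertibility noted above, there are uniformly bounded and uniformly Lipschitz functions $\psi_x$ with $\psi_x(\kappa)-\sum_sp_s\psi_x(g_s(x)\kappa)=f_x(\kappa)-Q(x)H_0$. As $\tilde g_s\cdot\kappa=g_s(x)\kappa+O(|y|)$, the quantity
\[ \sigma(\tilde g_s,\kappa)+y^2\big(\psi_x(\tilde g_s\cdot\kappa)-\psi_x(\kappa)\big) \]
is $O(|y|)$, and its mean over $s$ is $y^2Q(x)H_0+O(|y|^3)$ for every $\kappa$. Sum it along the word from right to left. If $r_0$ is small, we find that the difference in the lemma is within $(\theta\ell y^2+1)/2$ of a martingale with $\ell$ increments of size $O(|y|)$. Since $(\theta\ell y^2+t)^2\ge4\theta t\ell y^2$, the Azuma inequality proves the claim.
\end{proof}

We fix a small $\theta$, to be specified in the course of the proof. The implied constants in \eqref{track} and \eqref{V} below do not depend on it. The parameter $x_0$ is also regular for the family $(g_s^{-1})$, and we choose $r_0$ so that Lemma \ref{drift} holds for both families.

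Let $e_1,\dots,e_n$ be an orthonormal basis of weight vectors in $\mathfrak g_{\mathbb C}$, ordered so that the eigenvalues of $H$ satisfy $\eta_1>\eta_2\ge\dots\ge\eta_n$. Thus $e_1$ is a highest weight vector, and $\mathcal N$ is upper triangular. Let $a_-$ and $a_+$ be the smallest and the largest positive difference $\eta_v-\eta_u$. Fix $z_0=x_0+\mathrm iy_0$ with $y_0>0$ so small that
\begin{equation}\label{y0}
a_-^2y_0^{-8/3}\ge2a_+^2(2/r_0)^{8/3}.
\end{equation}

Given $\omega\in\{1,\dots,d\}^k$ and $z\in D(x_0,r_0)$, put $\kappa_k=1$, $\kappa_{m-1}=\tilde g_{\omega_m}\cdot\kappa_m$ and $\sigma_m=\sigma(\tilde g_{\omega_m},\kappa_m)$. We call $z$ tame for $\omega$ if
\[ |\sigma_{i+1}+\dots+\sigma_{i+\ell}-\ell y^2H|\le\theta\ell y^2+\log^2k\qquad\text{for all }0\le i<i+\ell\le k . \]
By Lemma \ref{drift}, a given $z$ fails to be tame with probability at most $k^{-11}$. Let $\mathcal A_k$ be the set of those $\omega$ for which $z_0$ is tame, and the points that are not tame have area at most $k^{-10}$. Then $\Pr(\mathcal A_k)\to1$.

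At a tame point we have
\begin{equation}\label{track}
\tilde g_{\omega_{i+1}}\cdots\tilde g_{\omega_{i+\ell}}=\kappa_ie^{\ell y^2H}Z,\qquad\log\|Z^{\pm1}\|\ll\theta\ell y^2+\log^2k .
\end{equation}
Indeed, the product equals $\kappa_ib_{i+1}\cdots b_{i+\ell}\kappa_{i+\ell}^{-1}$, where $b_m$ is bounded and upper triangular with diagonal $e^{\sigma_m}$. An entry in row $u$ of $b_{i+1}\cdots b_{i+\ell}$ is a sum over at most $(\ell+1)^n$ nondecreasing sequences of indices starting from $u$. Each such sequence has at most $n$ constant stretches. Applying tameness to the stretches bounds the entry by $\exp(\ell y^2\eta_u+O(\theta\ell y^2+\log^2k))$. This bounds $Z$, and also $Z^{-1}$ because $\det Z=1$.

\begin{lem}\label{propagate}
Suppose that $\omega,\omega'\in\mathcal A_k$ satisfy \eqref{close}, and have the same first $i\le k/2$ letters. Let $\kappa_i,\kappa_i'$ be the elements attached to them at $z_0$. Then the angle between the complex lines through $\kappa_ie_1$ and $\kappa_i'e_1$ tends to zero as $k\to\infty$, uniformly in $\omega,\omega'$ and $i$.
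\end{lem}

\begin{proof}
Let $w_\ell=g_{\omega_{i+1}}\cdots g_{\omega_{i+\ell}}$, and define $w_\ell'$ likewise from $\omega'$. The function $V_\ell=\log\|w_\ell^{-1}w_\ell'\|$ is subharmonic, and $0\le V_\ell\ll k$. In this proof tame means tame for both words. For each difference $a$ of two eigenvalues of $H$, let
\[ T_a(z)=-\log\max\{|(\kappa_i^{-1}\kappa_i')_{uv}|:\eta_v-\eta_u=a\}\in[0,\infty], \]
with $\kappa_i,\kappa_i'$ taken at $z$. It is enough to show that $T_a(z_0)\to\infty$ for all $a>0$. By \eqref{track}, at tame points
\begin{equation}\label{V}
V_\ell(z)=\max_a\big(a\ell y^2-T_a(z)\big)+O(\theta\ell y^2+\log^2k).
\end{equation}

We first work close to $x_0$. Let $r=k^{-1/5}$. At the tame points of $D(x_0,3r)$, the matrices $w_{k-i}$, $w'_{k-i}$ and their inverses have norm $\exp(O(k^{3/5}))$ by \eqref{track}. The sub-mean value inequality extends this bound to all of $D(x_0,2r)$. On the disc in \eqref{close} the inverse of the common prefix has norm at most $2$, so $\|w_{k-i}-w'_{k-i}\|\le2e^{-k/2}$ there. The three circles theorem now gives
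\[ \log\|w_{k-i}-w'_{k-i}\|\le O(k^{3/5})-k^{5/8}/5\qquad\text{on }D(x_0,r). \]
As $5/8>3/5$, we have $V_{k-i}\le1$ on this disc. If $\theta$ is small, \eqref{V} implies
\begin{equation}\label{inner}
T_a(z)\ge aky^2/4-O(\log^2k)\qquad\text{for }a>0\text{ and tame }z\in D(x_0,r).
\end{equation}

We carry this bound to $z_0$ by comparison with the function
\[ B(z)=\big(y/|z-x_0|^2\big)^{8/3},\qquad y>0 . \]
The operator $y^2\nabla^2$ is invariant under the map $z\mapsto-1/(z-x_0)$, so $y^2\nabla^2B=\frac{40}{9}B$. Let $\mathcal D$ be the set of tame points with $y>0$ and $r/2\le|z-x_0|\le r_0$, and put
\[ c_1=k^{1/20},\qquad T_*=c_1a_+^2(2/r_0)^{8/3}. \]
On $\mathcal D$ we have $B\le(2/r)^{14/3}y^2$, and hence $c_1B=o(ky^2)$ uniformly. We claim that
\[ c_*:=\inf_{z\in\mathcal D,\ a>0}\frac{T_a(z)+T_*}{a^2B(z)}\ge c_1 . \]
By \eqref{y0} this gives $T_a(z_0)\ge T_*$ for all $a>0$, which proves the lemma.

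Clearly $c_*>0$. Suppose that $c_*<c_1$, and choose $z_1\in\mathcal D$ and $a_1>0$ for which the ratio is less than both $c_1$ and $(1+\theta)c_*$. Let $y_1=\mathrm{Im}\,z_1$. By \eqref{inner} we have $|z_1-x_0|>r$. From $T_*<c_1a_+^2B(z_1)$ we get $y_1>2|z_1-x_0|^2/r_0$, and hence $|z_1-x_0|<r_0/2$ and $y_1>r^2$. Thus for $0<\delta<1/2$, all tame points of $D_1=D(z_1,\delta y_1)$ lie in $\mathcal D$. Put
\[ M=c_*B(z_1),\qquad\ell=\lfloor2a_1M/y_1^2\rfloor . \]
Then $M\ge T_*/(2a_+^2)\ge k^{1/20}$ and $\ell=o(k)$. On $D_1$,
\[ a\ell y^2-c_*a^2B(z)=M\big(a_1^2-(a-a_1)^2+O(\delta)\big). \]
There are only finitely many values of $a$. So if $\delta$ is small in terms of $H$, then throughout $D_1$ this expression is largest, and positive, for $a=a_1$. Let
\[ \phi(z)=a_1\ell y^2-c_*a_1^2B(z)+T_* . \]
We use the definition of $c_*$ for the terms of \eqref{V} with $a>0$, and $T_a\ge0$ for the others. This gives $V_\ell\le\phi+O(\theta M)$ at the tame points of $D_1$. The choice of $z_1$ gives $V_\ell(z_1)\ge\phi(z_1)-O(\theta M)$. The points that are not tame contribute $o(1)$ to the mean of $V_\ell$ over $D_1$. The sub-mean value inequality for $V_\ell$ and the Taylor formula for $\phi$ therefore yield
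\[ 0\le\frac{\delta^2}{8}y_1^2\nabla^2\phi(z_1)+O\big((\delta^3+\theta)M\big). \]
However,
\[ y_1^2\nabla^2\phi(z_1)=2a_1\ell y_1^2-\frac{40}{9}a_1^2M\le-\frac49a_-^2M . \]
This is a contradiction if first $\delta$ and then $\theta$ is chosen small enough. Neither choice depends on $r_0$ or $k$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{discs}]
All matrices are now evaluated at $z_0$. Let $L$ be a large constant and $m=\lfloor k/(2L)\rfloor$. For $0\le t<m$ put $G_t=\tilde g_{\omega_{tL+1}}\cdots\tilde g_{\omega_{tL+L}}$. Then $|G_t^{-1}\kappa_{tL}e_1|=e^{-\xi_t}$, where $\xi_t$ is the value of the highest root at $\sigma_{tL+1}+\dots+\sigma_{tL+L}$. We have $\xi_t\ll L$, and tameness gives $\sum_t\xi_t\ge mLy_0^2\eta_1/2$ for $\omega\in\mathcal A_k$. Hence $\xi_t\ge1$ for at least $\gamma m$ values of $t$, where $\gamma>0$ does not depend on $L$.

For each prefix of length $tL$ which occurs in $\mathcal C$, pick one word of $\mathcal C$ with this prefix, and let $v_t$ be its vector $\kappa_{tL}e_1$. For all other prefixes put $v_t=e_1$. Thus $v_t\in Ke_1$ is a function of $\omega_1,\dots,\omega_{tL}$. By Lemma \ref{propagate}, if $k$ is large, then every $\omega\in\mathcal C$ satisfies $|G_t^{-1}v_t|\le1$ for at least $\gamma m$ values of $t$.

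Given $\omega_1,\dots,\omega_{tL}$, this inequality has probability at most
\[ q(L)=\sup_{v\in Ke_1}\Pr(|G_0^{-1}v|\le1). \]
Up to a fixed conjugation, $G_0^{-1}$ is the random product of Lemma \ref{drift} for the family $(g_s^{-1})$. The group $K_{\mathbb C}$ preserves the cone over $Ke_1$, so for small $\theta$ that lemma shows that $q(L)\to0$ as $L\to\infty$. Choose $L$ with $q(L)^\gamma\le1/4$. Summing over the possible sets of indices $t$, we obtain $\Pr(\mathcal C)\le2^mq(L)^{\gamma m}\le2^{-m}$.
\end{proof}

\section{Proof of the theorems}

Section \ref{sec51} contains the proof of Theorem \ref{criterion}. Theorem \ref{main} and Corollary \ref{generic} are deduced in Section \ref{sec52}.

\subsection{From small balls to equidistribution}\label{sec51}

In the next two lemmas we assume condition (ii) of Theorem \ref{criterion}. Let $N=n^2$, and equip $\End\,\mathfrak g$ with the Hilbert--Schmidt inner product.

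\begin{lem}\label{subgroups}
There are $a'>0$ and events $\mathcal B_\ell$, determined by $X_1,\dots,X_{2N\ell}$, such that $\Pr(\mathcal B_\ell)\to1$ and, with $\rho=e^{-3A\ell}$,
\[ \Pr\big(\mathcal B_\ell,\ S_{2N\ell}\in(gLg')^{(\rho)}\big)\le e^{-a'\ell} \]
for all large $\ell$, all $g,g'\in G$ and all proper, closed, connected subgroups $L$.
\end{lem}

\begin{proof}
We use the same letter for $u\in G$ and $\Ad\,u$. Let $b=a/(2N)$. We first attach to each $u\in\mathcal G_\ell$ a unit vector $Y(u)\in\End\,\mathfrak g$ orthogonal to $u$, in such a way that for every linear functional $\varphi$ of norm $1$,
\begin{equation}\label{slab}
\nu^{*\ell}\big(\{u\in\mathcal G_\ell:|\varphi(u)|\le e^{-2A\ell},\ |\varphi(Y(u))|\ge1/\ell\}\big)\le Ne^{-b\ell}.
\end{equation}

A piece of rank $i$ will be a subset of $\mathcal G_\ell$ lying within $(3\ell)^{N-i}e^{-2A\ell}$ of a specified subspace $\mathcal V$ of dimension $i$. We start with $\mathcal G_\ell$ as the only piece of rank $N$. Given a piece of rank $i\ge2$, look for a functional $\varphi$ of norm $1$, whose restriction to $\mathcal V$ has norm at least $1/\ell$, such that the part of the piece where $|\varphi|\le e^{-2A\ell}$ has measure at least $e^{-(N+1-i)b\ell}$. Remove this part; it is a piece of rank $i-1$ with subspace $\mathcal V\cap\ker\varphi$. Repeat with the rest as long as possible, and treat the new pieces in the same way.

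There are at most $e^{(N-i)b\ell}$ pieces of rank $i$. There are none of rank $1$, since such a piece would have measure at least $e^{-a\ell/2}$ and be covered by $O(1)$ balls of radius $e^{-A\ell}$. Thus each $u\in\mathcal G_\ell$ ends up in the remainder of a piece of rank at least $2$. Choose a unit vector $Y(u)\perp u$ measurably in the subspace of that piece. The remainder of a piece of rank $i$ contributes less than $e^{-(N+1-i)b\ell}$ to \eqref{slab}, which is therefore proved.

Write $w=S_{2N\ell}=v_1u_1\cdots v_Nu_N$ with independent factors of distribution $\nu^{*\ell}$. If all $u_i\in\mathcal G_\ell$, put
\[ q_i=v_1u_1\cdots u_{i-1}v_i,\qquad B_i=q_iY(u_i)u_i^{-1}q_i^{-1},\qquad\Psi=\min_\Pi\max_i|(1-\Pi)B_i\Pi| , \]
where $\Pi$ runs over the orthogonal projections of $\mathfrak g$ other than $0$ and $1$. Each $B_i$ has trace $0$ and norm $1$, and $B_iw$ arises from $w$ by replacing $u_i$ with $Y(u_i)$. Let $\mathcal B_\ell$ be the event that all $u_i\in\mathcal G_\ell$ and $\Psi\ge2n/\ell$.

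Given the $u_i$, the distribution of $(q_1,\dots,q_N)$ converges weakly to the Haar measure on $G^N$, uniformly in the $u_i$. By compactness, $\Pr(\mathcal B_\ell)\to1$ will follow if $\Psi>0$ almost surely whenever the $B_i$ are independent Haar conjugates of fixed nonzero traceless matrices. In that case, almost surely for each $i$, either the span of $B_1,\dots,B_{i-1}$ contains all conjugates of $B_i$, or it does not contain $B_i$. This is because proper analytic subsets of $G$ have measure zero. The traceless matrices have dimension $N-1$, so the first case occurs for some $i$.

It remains to see that the conjugates of a nonscalar matrix generate $\End\,\mathfrak g_{\mathbb C}$ as a unital algebra. The algebra they generate is normalized by $G$. Its radical maps $\mathfrak g_{\mathbb C}$ to a proper invariant subspace, hence is zero. Its central idempotents are fixed by the connected group $G$, hence are scalar. So it equals $\End\,V_1$ for a factorization $\mathfrak g_{\mathbb C}=V_1\otimes V_2$ with $\dim V_1>1$. Its derivations are inner, so this is a tensor product of representations of $\mathfrak g$. If $\dim V_2>1$, then both $\End\,V_1$ and $\End\,V_2$ contain the adjoint representation. This gives a nonscalar invariant in $\End\,\mathfrak g_{\mathbb C}$, contrary to Schur's lemma. Thus $\Pr(\mathcal B_\ell)\to1$.

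We may assume that the Lie algebra $\mathfrak l$ of $L$ is nonzero. Let $\Pi_1,\Pi_2$ be the projections to $g'^{-1}\mathfrak l$ and $g\mathfrak l$. Consider the at most $N$ functionals $\varphi(Z)=\langle Ze,f\rangle$, where $e$ and $f$ run over orthonormal bases of $g'^{-1}\mathfrak l$ and $(g\mathfrak l)^\perp$. If $w\in(gLg')^{(\rho)}$, then $w\Pi_1=\Pi_2w+O(\rho)$, so all $\varphi(w)$ are $O(\rho)$. If $\mathcal B_\ell$ occurs as well, then $|(1-\Pi_2)B_iw\Pi_1|\ge n/\ell$ for some $i$, so $|\varphi(B_iw)|\ge1/\ell$ for some $i$ and $\varphi$. For given $i$ and $\varphi$, condition on all factors except $u_i$ and apply \eqref{slab}. The probability in the lemma is thus at most $N^3e^{-b\ell}$.
\end{proof}

\begin{lem}\label{fourier}
For large $t$ there are $k(t)\ll t$ and an event $\mathcal F_t$, determined by $X_1,\dots,X_{k(t)}$, such that $\Pr(\mathcal F_t)\to1$ and the distribution $\vartheta_t$ of $S_{k(t)}$ given $\mathcal F_t$ satisfies
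\[ \|\hat\vartheta_t(\pi)\|\le|\pi|^{-n}\qquad\text{for }e^{t/2}\le|\pi|\le e^t . \]
\end{lem}

\begin{proof}
Put $\delta=e^{-2t}$ and $\kappa=a'/(8A)$. Take $\epsilon$ from Theorem \ref{flat} with $\alpha=1/8$, and choose $i_0\ge1$ with $2^{-i_0}\kappa\le\epsilon$. Apply Lemma \ref{subgroups} to consecutive blocks of steps, with $\ell=\lfloor2^{1-i}t/(3A)\rfloor$ for $1\le i\le i_0$. Let $\vartheta$ be the distribution of the product of these blocks, conditioned on their events. Block $i$ shows that $\vartheta((gLg')^{(\rho)})\le\rho^{2\kappa}$ for $\rho=\delta^{2^{-i}}$. Consequently
\[ \vartheta((gLg')^{(\rho)})\le\delta^{-\epsilon}\rho^\kappa\qquad\text{for all }\rho\ge\delta . \]
This bound is preserved by convolution with any probability measure on either side.

Let $\check\vartheta$ be the image of $\vartheta$ under inversion. We apply Theorem \ref{flat} to $\vartheta*\check\vartheta$ and to its successive convolution squares, noting that $\mu_\delta$ is central and $\mu_\delta\le C\mu_\delta*\mu_\delta$. We obtain an integer $m$, independent of $t$, with $\|(\vartheta*\check\vartheta)^{*m}*\mu_\delta\|_2^2\le\delta^{-1/8}$. For $\delta^{-1/4}\le|\pi|\le\delta^{-1/2}$ we have $\hat\mu_\delta(\pi)=1+o(1)$, so by the Parseval formula
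\[ \|\hat\vartheta(\pi)\|^{4m}\ll\delta^{-1/8}/d_\pi\ll|\pi|^{-1/2}. \]
Repeating the construction on $9mn$ consecutive blocks proves the lemma.
\end{proof}

\begin{proof}[Proof of Theorem \ref{criterion}]
We begin with (ii)$\Rightarrow$(i). Let $\varepsilon=e^{-ck}$, and let $J$ be the least integer with $\exp(2^J)\ge\varepsilon^{-2}$. Let $\epsilon_j=1-\Pr(\mathcal F_{2^j})$, and fix $j_0$ so that Lemma \ref{fourier} applies and $\epsilon_j\le1/2$ for $j\ge j_0$. For each $j_0\le j\le J$ set aside $J-j+1$ blocks of $k(2^j)$ steps. Their total length is $O(2^J)$, so for small $c$ they all fit disjointly into the first $k/2$ steps. Call a block successful if its copy of the event $\mathcal F_{2^j}$ occurs. The probability that some $j$ has no successful block is at most $\sum_{j=j_0}^J\epsilon_j^{J-j+1}$, which tends to zero.

Condition on the set of successful blocks, assuming that it contains a block for each $j$. The blocks remain independent, and the last $\lfloor k/2\rfloor$ steps are unaffected. Let $\vartheta$ be the conditional distribution of $S_k$, and let $\chi$ be the heat kernel at time $\varepsilon^3$. Then $\|\mu_\varepsilon*\chi-\mu_\varepsilon\|_{\mathrm{TV}}\ll\varepsilon^{1/2}$, and $\|\hat\chi(\pi)\|\le e^{-\varepsilon^3|\pi|^2}\le|\pi|^{-n}$ for $|\pi|\ge\varepsilon^{-2}$. By Lemma \ref{fourier} and the Parseval formula,
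\[ \|\vartheta*\mu_\varepsilon*\chi-1\|_2^2\ll\sum_{\pi\text{ nontrivial}}d_\pi^2|\pi|^{-2n}\|\hat\nu(\pi)^{\lfloor k/2\rfloor}\|^2 . \]
Every term tends to zero by weak convergence, and the sum does so by dominated convergence. Averaging over the conditioning proves (i).

Conversely, assume (i). Let $\varepsilon=e^{-ck}$, and let $f$ be the density of $\nu^{*k}*\mu_\varepsilon$. Let $\mathcal G_k$ be the set of centers of those balls of radius $\varepsilon/2$ which have $\nu^{*k}$-measure at most $\varepsilon$. Since $n>1$, we have $f>2$ within distance $\varepsilon/2$ of any point outside $\mathcal G_k$. Hence $1-\nu^{*k}(\mathcal G_k)\ll\int_{\{f>2\}}f\dd\mu\le2\Delta_k(\varepsilon)$. Any ball of radius $\varepsilon/4$ which meets $\mathcal G_k$ has measure at most $\varepsilon$, so (ii) holds.
\end{proof}

\subsection{Analytic families}\label{sec52}

\begin{proof}[Proof of Theorem \ref{main}]
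Condition (ii) implies weak convergence to $\mu$, and hence (i). For the converse we cover $I$ by countably many short intervals. After an affine change of variable we may thus consider only $x\in[0,1)$, and assume that the $g_s$ are holomorphic on a neighborhood of $D(0,4)$.

On $D(0,2)$, each matrix entry of $g_\omega$, $\omega\in\{1,\dots,d\}^k$, differs from its Taylor polynomial of degree $k^2$ by at most $e^{O(k)}2^{-k^2}$. Fix $0<\alpha<1$, and apply Theorem \ref{separation} to these polynomials, one entry at a time. Let $E_\omega$ now denote the union of the $n^2$ exceptional sets. Let $q(\omega)$ be the supremum of $\Pr(\omega)$ over all weights. Grouping the words by the number of occurrences of each letter shows that $\sum_\omega q(\omega)\le(k+1)^d$. Hence the function
\[ Z_k(x)=\sum_{\omega:\,x\in E_\omega}q(\omega) \]
satisfies $\sum_k\int Z_k\dd\beta<\infty$ for every $\alpha$-measure $\beta$. By Frostman's lemma \cite[Chapter 8]{M}, the Borel set $N_\alpha$ on which $Z_k$ does not tend to zero has Hausdorff dimension at most $\alpha$. Let $E$ be the union of $\bigcap_{m\ge2}N_{1/m}$ and the countable exceptional set in \eqref{countable}. Then $E$ has dimension zero, and does not depend on the weights.

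Let $x\notin E$, and suppose that $\nu$ is adapted. Then $x$ is regular, and $x\notin N_\alpha$ for some $\alpha$. Let $A$ be the corresponding constant of Theorem \ref{separation}, and take $a$ and $\mathcal A_k$ from Theorem \ref{discs} with $x_0=x$. The set $\mathcal A_k'=\{\omega\in\mathcal A_k:x\notin E_\omega\}$ has probability tending to $1$. Consider the words of $\mathcal A_k'$ whose value at $x$ lies in a given ball of radius $e^{-(A+1)k}$ in $G$. By Theorem \ref{separation}, any two of them satisfy \eqref{close}. By Theorem \ref{discs}, their total probability is at most $e^{-ak}$.

Let $\mathcal G_k$ be the set of those atoms of $\nu^{*k}$ which receive at least half of their mass from $\mathcal A_k'$. Then $1-\nu^{*k}(\mathcal G_k)\le2(1-\Pr(\mathcal A_k'))$, and $\nu^{*k}(\mathcal G_k\cap B)\le2e^{-ak}$ for all the balls $B$ above. Theorem \ref{criterion} now gives (ii).
\end{proof}

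\begin{proof}[Proof of Corollary \ref{generic}]
For $\varepsilon<\varepsilon'$ we have $\Delta_k(\varepsilon')\le\Delta_k(\varepsilon)+O(\varepsilon/\varepsilon')$, so it is enough to consider rational $c$ in \eqref{goal}. Thus \eqref{goal} is a Borel condition on the tuple and the weights, and the exceptional tuples form a Suslin set. Suppose that its dimension exceeds $s>dn-1$. By a theorem of Davies \cite{D}, it contains a compact set of positive and finite $s$-dimensional measure. We may take this set inside an analytic chart whose domain is a ball in $\mathbb R^{dn}$.

By the slicing theorem \cite[Theorem 10.10]{M}, in almost every direction a set of lines of positive measure meets the compact set in dimension $s-dn+1>0$. On the other hand, the nonconstant analytic function $\tr\,\Ad\,g_1$ is nonconstant on almost every line through the ball. So one of these lines is a nontrivial family, contradicting Theorem \ref{main}. The last assertion follows because almost every pair generates a dense subgroup \cite{A}.
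\end{proof}

\end{document}
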